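\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{H_{\text{dim}}}
\DeclareMathOperator{\NUE}{NUE}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\KE}{KE}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[A Hausdorff Dimension Dichotomy in $\HH(2)$]{A Hausdorff Dimension Dichotomy for Non-Uniquely Ergodic Directions in $\HH(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

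\begin{abstract}
I determine the Hausdorff dimension of the set of non-uniquely ergodic directions for every translation surface in $\HH(2)$, the stratum of exchanges of four intervals. It is $\frac12$ or $0$, and a Diophantine condition on five areas decides which. The same value is obtained for the directions of Keane's type, in which Lebesgue measure is ergodic and a second ergodic measure is singular.
\end{abstract}
\maketitle

\section{Introduction}

A minimal interval exchange transformation (IET) of four intervals has one or two ergodic probability measures [Ka], [V1]. Keane [K] found examples in which one of them is Lebesgue measure and the other is singular. Chaika [C] showed that the singular measure can have arbitrarily small Hausdorff dimension. Those examples are made by choosing the lengths of the intervals freely. This paper asks how many non-uniquely ergodic systems are present in a family that is given in advance. The natural families are the straight line flows on a translation surface, one for each direction. For four intervals the surface lies in the stratum $\HH(2)$.

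\vspace{2mm}

Masur [M2] proved that the non-uniquely ergodic directions on any surface have Hausdorff dimension at most $\frac12$. Athreya and Chaika [AC] proved that equality holds for almost every surface in $\HH(2)$. On a Veech surface the set is countable [V2]. Chaika and Masur [CM] ask whether a value other than $0$ and $\frac12$ ever occurs. The main results here are the following.

\vspace{2mm}

1) In $\HH(2)$ no other value occurs, and an explicit series decides between the two (Theorem 1). In particular the problem is solved for every L-shaped billiard table (Corollary 2).

\vspace{1mm}

2) Directions of Keane's type have the same dimension as all non-uniquely ergodic directions (Theorem 1). As a consequence the 4-IETs of Keane's type have dimension $\frac52$ (Corollary 3).

\vspace{1mm}

3) Divergence of the corresponding series forces dimension $0$ in every stratum (Theorem 2).

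\vspace{2mm}

The closest earlier result is the dichotomy of Cheung, Hubert and Masur [CHM] for a one-parameter family of double covers of the torus. It followed work of Cheung [Ch] and was extended to arbitrary slits by Wei [W1]. The form of my Diophantine condition comes from [CHM], as does the idea of counting the steps needed to cross a Liouville range of scales. Eigenform loci are studied in [WY], and almost everywhere results for other strata are in [CM] and [W2]. Cheung and Masur [ChM] proved that every non-Veech surface of genus two has minimal non-ergodic directions. Like them, I use McMullen's splittings [Mc2] and the summable area criterion of Masur and Smillie [MS]. The new point is that the area exchanged between successive splittings can always be reduced, except while the surface imitates a Veech surface, and that the duration of such an imitation can be read from the periods. For general surfaces in other strata the question of [CM] remains open.

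\vspace{2mm}

Section 2 recalls the results that are quoted, and Section 3 fixes notation. The theorems are stated in Section 4. Section 5 studies a single change of splitting, and Section 6 contains the proofs.

\section{Review of Translation Surfaces and Earlier Results}

A translation surface $X$ is a compact Riemann surface with a nonzero holomorphic 1-form $\omega$. We assume that the genus is at least 2 and the area is 1, and write $\Sigma$ for the set of zeros. The stratum $\HH(2)$ consists of the surfaces of genus 2 with a single zero. Let $g_t=\operatorname{diag}(\exp(t),\exp(-t))$, and let $r_\theta$ rotate the direction $\theta$ to the vertical.

Only countably many directions contain a saddle connection, and we discard them throughout. In all other directions the flow is minimal. An invariant probability measure $\mu$ for the vertical flow is locally the product of a transverse measure and vertical length. The transverse measure defines a class $x_\mu\in H^1(X,\Sigma;\R)$.

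\begin{known}[{[Ka], [V1]}]
The number of ergodic probability measures is at most the genus. Distinct invariant probability measures have linearly independent classes, and any two of these classes have intersection number zero.
\end{known}

\begin{known}[{[M2]}]
The non-uniquely ergodic directions on any translation surface have Hausdorff dimension at most $\frac12$.
\end{known}

\begin{known}[{[T]}]
Let $\delta(t)$ be the length of the shortest noncontractible closed curve on $g_tX$. If $\int_0^\infty\delta(t)^2\,dt=\infty$, then area is ergodic for the vertical flow.
\end{known}

The shortest saddle connection is no longer than the shortest noncontractible curve, so Theorem C also holds with its length in place of $\delta(t)$.

\begin{known}[{[Mc1], [Mc2], [EMM]}]
Let $X\in\HH(2)$. If $X$ is a Veech surface, then there is a non-scalar endomorphism $E$ of $H_1(X;\Z)$, self-adjoint for the intersection form, with $E^*\omega=\lambda\omega$ for some $\lambda\in\R$. Otherwise, for every arc $I$ and every $t_0$, the surfaces $g_tr_\theta X$ with $\theta\in I$ and $t\ge t_0$ are dense in $\HH(2)$.
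\end{known}

\section{Definitions and Notation}

$\Hd$ denotes Hausdorff dimension; see [F].

\begin{defn}
$\NUE(X)$ is the set of directions in which the flow is not uniquely ergodic. $\NE(X)$ is the set in which area is not ergodic. The directions in $\KE(X)=\NUE(X)\setminus\NE(X)$ are of \emph{Keane's type}: area is ergodic and there is a singular ergodic measure.
\end{defn}

Let $H=H_1(X,\Sigma;\Z)$. For $v,w\in H$ put $\hol(v)=\int_v\omega\in\R^2$ and
\[
|v|=|\hol(v)|,\qquad v\times w=\det(\hol(v),\hol(w)).
\]
Fix a norm $\|\cdot\|$ on $H$. The class of a saddle connection satisfies $\|v\|\le C_X|v|$. Here and below $C_X$ denotes a constant that depends on $X$ and on the fixed choices. In $\HH(2)$ we have $H=H_1(X;\Z)$, with its intersection form $\langle\cdot,\cdot\rangle$.

\begin{defn}
If $X\in\HH(2)$, then $\LL\cong\Z^5$ is the kernel of the map $\bigwedge^2H\to\Z$ given by the intersection form. In any other stratum $\LL=\bigwedge^2H$. The \emph{area vector} $\Omega\in\R^d$ lists the values of $v\wedge w\mapsto v\times w$ on a fixed basis of $\LL$.
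\end{defn}

\begin{defn}
Let $Q(T)=\inf\{q\in[1,\infty):\dist(q\Omega,\Z^d)<\exp(-T)\}$. We say that $X$ \emph{satisfies} (P) if
\[
\sum_{j\ge0}\frac1{Q(2^j)}<\infty .\tag{P}
\]
\end{defn}

The function $Q$ is nondecreasing and is unchanged by the action of $SL_2(\R)$. Condition (P) does not depend on the basis or on the scaling of $\Omega$. It fails if $\Omega$ is proportional to an integer vector.

\begin{rem}
Otherwise, divide $\Omega$ by a nonzero entry and let $q_1<q_2<\cdots$ be the denominators of the best simultaneous approximations to the result. Then (P) is the P\'erez-Marco condition
\[
\sum_k\frac{\log\log q_{k+1}}{q_k}<\infty .
\]
Indeed, we may restrict $q$ to the integers. If $\rho_k$ is the error of $q_k$, then $Q(T)=q_k$ for $\rho_k<\exp(-T)\le\rho_{k-1}$. Also $(2q_{k+1})^{-1}\le \rho_k\le Cq_{k+1}^{-1/d}$, and each dyadic interval contains a bounded number of the $q_k$. The equivalence follows by summation by parts.
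\end{rem}

\begin{defn}
A \emph{splitting} of $X\in\HH(2)$ is a decomposition into two pieces. One is a cylinder with a single saddle connection on each boundary component. The other is a flat torus cut along an embedded segment, the \emph{slit}. Their areas are $A$ and $B$ respectively, and $\kappa=\min(A,B)$. The homology of the slit torus is $\Lambda\subset H$.
\end{defn}

\begin{defn}
A \emph{frame} $S$ is a splitting together with the class $v$ of the core of the cylinder, the class $w$ of a saddle connection crossing the cylinder, and a basis $p,y$ of $\Lambda$, such that
\[
v\times w=A,\qquad p\times y=B,\qquad 0<v\times p\le B/3,\qquad |p|\le|v| .
\]
Its \emph{cost} is $\eps=v\times p$. Put
\[
\alpha=\frac{p\times w}{\eps},\qquad \beta=\frac{v\times y}{\eps},\qquad \varphi=\frac{w\times y}{\eps},\qquad \Phi=\frac{AB}{\eps^2}.
\]
By adding multiples of $v$ to $w$ and of $p$ to $y$, we always arrange that $|\alpha|,|\beta|\le\frac12$. The frame is \emph{cheap} if $\eps\le c_0\kappa$, where $c_0\le10^{-3}$ is a small absolute constant.
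\end{defn}

The classes $v,w,p,y$ form a symplectic basis of $H$. Linear algebra in the plane gives
\begin{equation}\label{eq:basic}
\hol(y)=\beta\hol(p)-\frac B\eps\hol(v),\qquad
\hol(w)=\frac A\eps\hol(p)-\alpha\hol(v),
\end{equation}
and therefore $\varphi+\alpha\beta=\Phi$. For a cheap frame $1\le\Phi\le\eps^{-2}$.

\section{New Results}

\begin{thm}
Let $X\in\HH(2)$. If $X$ satisfies \textup{(P)}, then for every arc $I$ of directions
\[
\Hd(\NE(X)\cap I)=\Hd(\KE(X)\cap I)=\Hd(\NUE(X)\cap I)=\tfrac12 .
\]
If $X$ does not satisfy \textup{(P)}, then $\Hd(\NUE(X))=0$.
\end{thm}

The second half holds in general.

\begin{thm}
If a translation surface $X$ in any stratum does not satisfy \textup{(P)}, then $\Hd(\NUE(X))=0$.
\end{thm}

Failure of (P) is rare in the sense of dimension and typical in the sense of category. Part (c) below was suggested in [CM], on the basis of Boshernitzan's appendix to [Ch].

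\begin{cor}
\textup{(a)} Every non-Veech surface in $\HH(2)$ with algebraic periods has $\Hd(\NUE(X))=\frac12$.

\textup{(b)} In the 7-dimensional space $\HH(2)$, the surfaces with $\Hd(\NUE(X))=0$ form a set of Hausdorff dimension 3.

\textup{(c)} In every stratum, $\Hd(\NUE(X))=0$ for a residual set of surfaces.
\end{cor}

\begin{cor}
Let $a,b>1$, and consider billiards in the table $([0,a]\times[0,1])\cup([0,1]\times[0,b])$. The non-uniquely ergodic directions have Hausdorff dimension $\frac12$ if the vector $(a-b,\,ab-a)$ is irrational and satisfies the P\'erez-Marco condition. Otherwise they have dimension $0$.
\end{cor}

\begin{cor}
The minimal IETs with permutation $(4213)$ for which Lebesgue measure is ergodic and a second ergodic measure is singular form a subset of the 3-simplex of Hausdorff dimension $\frac52$.
\end{cor}

The minimal non-uniquely ergodic IETs with this permutation lie on disjoint segments, whose union has dimension $\frac52$ by [AC]. The IETs in Corollary 3 are only the endpoints of these segments, and yet they have the same dimension.

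\section{Preliminary Lemmas}

Throughout this section $X\in\HH(2)$.

\begin{lem}\label{l:split}
Given a frame, let $u,u^*\in\Lambda$ satisfy $u\times u^*=B$ and $0<v\times u<B$. Then the torus is the union of a cylinder with core $u$ and a parallelogram with sides $v,u$. This cylinder and its complement form a new splitting. The homology of the new torus is generated by $v$ and $w+u$. The saddle connections crossing the new cylinder have the classes $u^*+v+ku$, $k\in\Z$.
\end{lem}

\begin{proof}
The vector $u$ is primitive, so the torus is foliated by closed geodesics of holonomy $\hol(u)$. Those that meet the slit sweep out a parallelogram of area $v\times u<B$. The others fill a cylinder. The parallelogram is glued along its sides $v$ to the two boundary components of the old cylinder. Together they form the torus with periods $v$ and $w+u$, cut along a segment $u$. The core and a crossing class of the new cylinder generate the symplectic complement of $\Z v+\Z(w+u)$, and this complement is $\Z u+\Z(u^*+v)$.
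\end{proof}

Let $m$ and $n\ge1$ be coprime integers with
\[
0<\eps':=\eps\,|m+n\beta|\le\kappa/2 .
\]
The \emph{move} $(m,n)$ applies Lemma \ref{l:split} to $u=\pm(mp+ny)$, with the sign chosen so that $v\times u=\eps'$, and sets $v'=u$ and $p'=-v$. It transfers a parallelogram of area $\eps'$ from one piece to the other, and the two pieces exchange the roles of torus and cylinder. We call $\eps'$ the cost of the move.

\begin{lem}\label{l:move}
A move produces a frame $S'$ of cost $\eps'$, with $A'=B-\eps'$ and $B'=A+\eps'$. Moreover
\begin{equation}\label{eq:beta}
\beta'\equiv\frac{n\varphi-m\alpha}{m+n\beta}=\frac{n\Phi}{m+n\beta}-\alpha\pmod 1,
\end{equation}
\begin{equation}\label{eq:length}
\frac{nB}{2\eps}\le\frac{|v'|}{|v|}\le\frac{3nB}{2\eps}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:basic}, $\pm\hol(u)=(m+n\beta)\hol(p)-(nB/\eps)\hol(v)$. Since $|m+n\beta|\le B/(2\eps)$ and $|p|\le|v|$, this gives \eqref{eq:length}. In particular $|v'|\ge\frac32|v|$, so $|p'|\le|v'|$. Also $\eps'\le A/2$ gives $\eps'\le B'/3$. Finally $y'\equiv-(w+u)$ modulo $v$. Hence $\beta'\equiv-(u\times w)/(v\times u)$, which is \eqref{eq:beta}.
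\end{proof}

\begin{lem}\label{l:angle}
Along any infinite sequence of moves starting at $S$, the directions of the cores converge to a direction within $6\eps/|v|^2$ of that of $v$.

Suppose that $S$ is cheap, and that two such sequences begin with different moves, each with $N\le n\le2N$ and cost at most $2\eps$. Then their limits are at least $\eps/\ell^2$ apart, where $\ell=NB|v|/(2\eps)$.
\end{lem}

\begin{proof}
By \eqref{eq:length}, the sine of the angle between $v$ and $v'$ is $\eps'/(|v||v'|)\le\eps/|v|^2$, and
\[
\frac{\eps'}{|v'|^2}\le\frac{2\eps}B\cdot\frac{\eps}{|v|^2}\le\frac23\cdot\frac\eps{|v|^2}.
\]
Summing a geometric series proves the first claim.

In the second claim the two new cores are independent vectors of $\Lambda$ with lengths in $[\ell,6\ell]$. So the angle between them is at least $B/(36\ell^2)$. Each limit is within $12\eps/\ell^2$ of its core, and $B/36-24\eps\ge\eps$.
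\end{proof}

If $\beta$ is not too small, many moves reduce the cost. If it is very small, many moves keep the cost and enlarge $\beta$. In the next two lemmas $N$ is an integer larger than an absolute constant.

\begin{lem}\label{l:reduce}
Let $S$ be cheap with $|\beta|\ge1/N$. Then at least $N/(4\log N)$ moves with $N\le n\le2N$ satisfy
\[
\frac{\eps}{40\log N}\le\eps'\le\frac\eps2 .
\]
\end{lem}

\begin{proof}
For each prime $n\in[N,2N]$ let $m$ be an integer nearest to $-n\beta$. Then $0<|m|<n$, so $m$ and $n$ are coprime, and $|m+n\beta|\le\frac12$. There are at least $N/(2\log N)$ such primes. The fractions $-m/n$ are distinct, and hence at least $1/(4N^2)$ apart. Those with $|m+n\beta|<1/(40\log N)$ lie within $1/(40N\log N)$ of $\beta$, so there are at most $N/(5\log N)+1$ of them.
\end{proof}

\begin{lem}\label{l:keep}
Let $S$ be cheap with $|\beta|<N^{-3}$ and $\eps^{-2}\le N^{1/2}$. Then at least $N/4$ of the moves $(1,n)$ with $N\le n\le2N$ satisfy $|\beta'|\ge N|\beta|$. All of them satisfy $|\eps'/\eps-1|\le2N^{-2}$.
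\end{lem}

\begin{proof}
We have $\eps'/\eps=1+n\beta$. By \eqref{eq:beta}, $\beta'\equiv G(n)$, where
\[
G(s)=\frac{s\Phi}{1+s\beta}-\alpha,\qquad G''(s)=\frac{-2\beta\Phi}{(1+s\beta)^3}.
\]
Let $k=\lfloor N/3\rfloor$ and $N\le n<N+k$. Then
\[
k^2|\beta|\le|G(n)-2G(n+k)+G(n+2k)|\le3k^2\Phi|\beta|<\tfrac12 .
\]
So one of the three values is at distance at least $k^2|\beta|/4\ge N|\beta|$ from $\Z$. These $k$ triples are disjoint.
\end{proof}

The next lemma connects the number $\beta$ with the Diophantine properties of $X$.

\begin{lem}\label{l:test}
From a cheap frame of cost $\eps_0$, at most two moves with $n\le2$ and costs in $[0.9\eps_0,1.1\eps_0]$ lead to a frame for which
\begin{equation}\label{eq:tested}
\dist(q\Omega,\Z^5)\le C_X|v|^2\eps^{-5}|\beta|\qquad\text{for some } q\in[1,2/\eps].
\end{equation}
\end{lem}

We call a frame satisfying \eqref{eq:tested} \emph{tested}.

\begin{proof}
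In this proof unadorned symbols refer to the initial frame $S$. The classes
\[
v\wedge p,\quad p\wedge w,\quad v\wedge y,\quad w\wedge y,\quad v\wedge w-p\wedge y
\]
form a basis of $\LL$. Their areas divided by $\eps$ are $1,\alpha,\beta,\varphi$ and $(A-B)/\eps$. Let $D$ be the largest distance from one of these numbers to $\Z$.

By Lemma \ref{l:split} with $u=p$, each of $v,w,p,y+v$ is the class of a saddle connection. By \eqref{eq:basic} their lengths are $O(|v|/\eps)$. So the matrix expressing the frame in a fixed symplectic basis has entries at most $C_X|v|/\eps$. It is symplectic, so the same is true of its inverse. Hence
\[
\dist(\Omega/\eps,\Z^5)\le C_X|v|^2\eps^{-2}D .
\]
It is therefore enough to reach a frame with $|\beta|\ge\gamma$, where $\gamma=\eps^3D$. We may assume $D>0$.

Let $S_1,S_2$ be obtained from $S$ by the moves $(1,1),(1,2)$, and let $S_{11},S_{12}$ be obtained from $S_1$ in the same way. Examine $S,S_1,S_2,S_{11},S_{12}$ in this order, and stop at the first with $|\beta|\ge\gamma$. Each move used starts at a frame with $|\beta|<\gamma\le\eps^3$, so it changes the cost by a factor $1+O(\gamma)$.

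Suppose that we do not stop. Write $\approx$ for congruence modulo 1 up to an error $O(\gamma\eps^{-2})$. Since $\varphi=O(\eps^{-2})$, formula \eqref{eq:beta} gives $n\varphi-\alpha\approx0$ for $n=1,2$. So $\varphi\approx0$ and $\alpha\approx0$. The same argument applied to $S_1$ gives $\varphi_1\approx0$.

For $S_1$ we have $u=p+y$ and $u^*=y$. Thus $w_1=y+v$, and $y_1=kv-(w+u)$ with $k=O(\eps^{-2})$. Therefore
\[
\eps_1\varphi_1=w_1\times y_1=\eps\varphi-(A-B)-\eps_1-k\eps\beta .
\]
Since $\eps_1=\eps(1+\beta)$, it follows that $(A-B)/\eps\approx0$. So $D=O(\gamma\eps^{-2})=O(\eps D)$, which is false if $c_0$ is small enough.
\end{proof}

The last lemma is used only for directions of Keane's type. It removes a definite fraction of the smaller piece and then returns to a small cost.

\begin{lem}\label{l:shrink}
Let $K\ge2$ be an integer, and let $S$ be a frame with $B\le A$ and $\eps<B^2/(200K^3)$. Then there is a move with $n=1$ and cost in $[B/4,B/2]$, followed by a move with $n\le K$ and cost in $[\eps B/4,\,B/(2K)]$.
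\end{lem}

\begin{proof}
Take three consecutive integers $m$ with $\eps(m+\beta)\in[B/4,B/2]$. The move $(m,1)$ gives $\beta'\equiv\Phi/(m+\beta)-\alpha$. The second difference of this function of $m$ equals $2AB\eps/s^3$ for some $s\in[B/4,B/2]$, so it lies in $[32\eps,128\eps/B^2]$.

Suppose that all three values were within $\eps$ of rationals with denominator at most $K$. The second difference of those rationals would then lie in $(0,K^{-3})$, which is impossible. So for one of the three moves, $\beta'$ is farther than $\eps$ from all such rationals. By Dirichlet's theorem there are coprime $m',n'$ with $1\le n'\le K$ and $|m'+n'\beta'|\le1/K$, and we have just shown that $|m'+n'\beta'|\ge\eps$. The move $(m',n')$ is allowed because $\kappa'\ge B/2$.
\end{proof}

\section{Proofs of the Theorems}

\begin{proof}[Proof of Theorem 2]
Let $\theta\in\NUE(X)$, and rotate so that $\theta$ is vertical. Let $x=\operatorname{Re}\omega$ and $y=\operatorname{Im}\omega$, and let $\mu$ be an invariant probability measure other than area. Its transverse measure has no atoms. Replacing horizontal length by the average of the two transverse measures gives a translation surface $X'$ with the same foliations, and with classes $x'=(x+x_\mu)/2$ and $y$. (This device is also used in [CT].) Area on $X'$ is not ergodic.

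For $n\in\mathbb N$ let $v_n$ be a shortest saddle connection of $g_nX'$, and let $\delta_n$ be its length there. Lengths change by a bounded factor in unit time, so Theorem C gives $\sum\delta_n^2<\infty$. Since $v_n$ crosses the vertical foliation monotonically, $x(v_n)$ and $x_\mu(v_n)$ have the same sign. Hence
\[
|x(v_n)|,\ |x_\mu(v_n)|\le2\delta_n\exp(-n),\qquad |y(v_n)|,\ \|v_n\|\le C_{X'}\,\delta_n\exp(n).
\]
Also $|y(v_n)|\to\infty$, because there is no vertical saddle connection. From now on we regard $v_n$ as a homology class on $X$. The bounds above give
\begin{equation}\label{eq:summable}
\sum_n|v_n\times v_{n+1}|<\infty .
\end{equation}

We claim that $v_n\wedge v_{n+1}\in\LL$ for large $n$. Only $X\in\HH(2)$ needs an argument. By Theorem A, $x$ and $x_\mu$ span a Lagrangian plane in $H^1(X;\R)$. So the intersection form on $H$ can be written as $x\wedge y_1+x_\mu\wedge y_2$ with fixed classes $y_1,y_2$. The integer $\langle v_n,v_{n+1}\rangle$ is therefore at most a constant times $\delta_n\delta_{n+1}$, and it eventually vanishes.

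Fix a power of two $M$, and put $T_j=8M2^j$. Choose $q_j\in[1,2Q(T_j)]$ with $\dist(q_j\Omega,\Z^d)<\exp(-T_j)$. For large $j$ and $2^j\le n\le M2^j$, the number $q_j(v_n\times v_{n+1})$ is within $\exp(-5M2^j)$ of an integer. So
\[
\text{either}\quad|v_n\times v_{n+1}|\ge\frac1{4Q(T_j)}\quad\text{or}\quad|v_n\times v_{n+1}|\le\exp(-5M2^j).
\]
Each $n$ lies in at most $1+\log_2M$ of these ranges, and $\sum_j1/Q(T_j)=\infty$. By \eqref{eq:summable} there are infinitely many $j$ for which the second alternative holds throughout the range.

For such $j$, when it is large, the directions of $v_{2^j}$ and $v_{M2^j}$ differ by at most $\exp(-4M2^j)$. The second of them is within $\exp(-M2^j)$ of $\theta$. Thus, for infinitely many $j$, the direction $\theta$ is within $2\exp(-M2^j)$ of the direction of a class of norm at most $\exp(2^j)$. There are at most $C_X\exp(h2^j)$ such classes, where $h$ is the rank of $H$. So $\Hd(\NUE(X))\le h/M$, and $M$ is arbitrary.
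\end{proof}

For the rest of the proof of Theorem 1, let $X\in\HH(2)$ satisfy (P), and fix $0<\eta<\frac1{100}$. For a frame $S$ put
\[
t=\log|v|,\qquad N=\lceil|v|^\eta\rceil,\qquad
R(S)=\frac{C_1}\eta\Big(\eps+\sum_{2^j\ge t/8}\frac1{Q(2^j)}\Big),
\]
where $C_1$ is a large absolute constant. A \emph{root} is a tested frame with
\[
t\ge t_*,\qquad \eps\ge\exp(-\sqrt t),\qquad R(S)\le c_0\kappa/4 ,
\]
where $t_*$ is large in terms of $X$ and $\eta$. We grow a tree from a root by the following rule.

\begin{itemize}
\item If $|\beta|<N^{-3}$, call $S$ \emph{trapped} and put $N_S=N$. Its successors are the frames with $|\beta'|\ge N|\beta|$ given by Lemma \ref{l:keep}.
\item Otherwise call $S$ \emph{free} and put $N_S=N^4$. Apply Lemma \ref{l:reduce} with $N_S$ in place of $N$, and apply Lemma \ref{l:test} to each resulting frame. The tested frames so obtained are the successors of $S$.
\end{itemize}

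\begin{prop}\label{p:tree}
The rule can be applied indefinitely from a root $S_0$. Every frame in the tree is cheap and satisfies $\eps\ge\exp(-\sqrt t)$. Each has at least $N_S/(4\log N_S)$ successors, and these satisfy
\begin{equation}\label{eq:succ}
N_S\le|v^+|/|v|\le N_S\exp(O(\sqrt t)).
\end{equation}
Along every branch $\eps\ge\exp(-t^{1/3})$ eventually, and the costs of all the moves add up to at most $R(S_0)$.
\end{prop}

\begin{proof}
We argue by induction along a branch. Suppose that the frames so far are cheap and satisfy $\eps\ge\exp(-\sqrt t)$. Then Lemmas \ref{l:reduce}--\ref{l:test} apply, and \eqref{eq:succ} follows from \eqref{eq:length}. In particular each step multiplies $t$ by at least $1+\eta$. It multiplies the cost by at least $t^{-2}$. So the bound $\eps\ge\exp(-\sqrt t)$ persists, and $\log(1/\eps)$ grows at most like a multiple of $\log^2t$.

It remains to bound the total cost up to the next frame by $R(S_0)$. This will also show that the next frame and the intermediate ones are cheap, because their costs are at most $R(S_0)$ and the areas have changed by at most $R(S_0)$.

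Cut the branch after each free frame, and call the pieces \emph{runs}. Run $i$ begins with a tested frame, with parameters $\eps_i,\beta_i,t_i$. By Lemma \ref{l:keep} all costs in the run lie in $[0.9\eps_i,1.1\eps_i]$. By Lemmas \ref{l:reduce} and \ref{l:test}, $\eps_{i+1}\le\frac23\eps_i$. The moves from a frame of run $i$ to its successor cost $O(\eps_i)$ in total.

A step from a trapped frame multiplies $|\beta|$ by at least $\exp(\eta t)$, and it increases $t$ by at most $2\eta t$. So a frame of run $i$ with $t=\tau$ satisfies
\[
\tfrac12\ge|\beta|\ge|\beta_i|\exp\big((\tau-t_i)/2\big).
\]
By \eqref{eq:tested} there is $q\in[1,2/\eps_i]$ with $\dist(q\Omega,\Z^5)\le\exp(3t_i)|\beta_i|$. If $\tau\ge14t_i$, the right side is less than $\exp(-\tau/4)$, and therefore
\[
\eps_i\le\frac2{Q(\tau/4)} .
\]
Each run has $O(1/\eta)$ frames with $\tau<14t_i$. Together these contribute $O(\eps_0/\eta)$ to the total cost, where $\eps_0$ is the cost of the root. For each $j$, the whole branch has $O(1/\eta)$ frames with $2^j\le\tau/4<2^{j+1}$. So the remaining frames contribute $O\big(\eta^{-1}\sum_{2^j\ge t_0/8}1/Q(2^j)\big)$. The total is at most $R(S_0)$ if $C_1$ is large enough.
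\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorems B and 2, it is enough to prove the lower bounds for $\NE(X)\cap I$ and $\KE(X)\cap I$ when (P) holds.

\vspace{2mm}

\emph{Step 1: a root.} The surface $X$ is not Veech. Otherwise take $E$ and $\lambda$ from Theorem D, and let $\lambda'\ne\lambda$ be the eigenvalue of $E$ on the kernel of $\hol$ in $H\otimes\R$. Then
\[
\langle Ea,b\rangle=\lambda'\langle a,b\rangle+(\lambda-\lambda')\,a\times b\qquad(a,b\in H).
\]
So $(\lambda-\lambda')\Omega$ is an integer vector, contrary to (P).

Consider an L-shaped surface, with opposite sides identified, whose corner rectangle has a vertical side $v$ of length 1 and a very short horizontal side $p$. Let the arm attached along $v$ have area $\frac13$. This surface has a frame with $A=\frac13$ and with cost as small as we like in terms of $\eta$. Every nearby surface has a frame with nearly the same data.

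By Theorem D, some $g_sr_\theta X$ is such a nearby surface, with $\theta$ in the middle third of $I$ and $s$ large. Directions on it within $\frac1{10}$ of the vertical come from directions in $I$. Replace $X$ by this surface. This changes neither $Q$ nor the dimensions in question, and by Lemma \ref{l:angle} all the directions constructed below come from $I$.

Now make one move with $n$ very large. Use Lemma \ref{l:reduce} if $\beta\neq0$, and the move $(1,n)$ if $\beta=0$. Then apply Lemma \ref{l:test}. The cost has been multiplied by a factor between $1/(50\log n)$ and $2$, while $|v|$ has been multiplied by at least $n$. Since the series in (P) converges, the result is a root $S_0$.

\vspace{2mm}

\emph{Step 2: dimension.} Each branch of the tree grown from $S_0$ has a limit direction. Give the successors of each frame equal weight, and let $\sigma$ be the resulting probability measure on directions. By Proposition \ref{p:tree}, the number of successors of a frame is at least $(|v^+|/|v|)^{1-\eta}$ for each successor. So the branches through a frame $S$ have total weight at most $(|v_0|/|v|)^{1-\eta}$. By Lemma \ref{l:angle}, two branches that separate at $S$ have limits at least $|v|^{-2-10\eta}$ apart.

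Let $J$ be a short arc, of length $\rho$, that contains the limit of some branch. Let $S$ be the first frame on this branch with $|v|^{-2-10\eta}\le\rho$. Every branch with limit in $J$ passes through $S$. Hence
\[
\sigma(J)\le|v_0|\,\rho^{(1-\eta)/(2+10\eta)} .
\]
By the mass distribution principle [F], the limit directions have dimension at least $(1-\eta)/(2+10\eta)$. This tends to $\frac12$ as $\eta\to0$.

\vspace{2mm}

\emph{Step 3: non-ergodic directions.} Fix a branch with limit $\theta$, and number all its frames, including the intermediate ones, by $k=0,1,2,\dots$. Let $U_k$ be the smaller piece of the $k$th splitting, taken to be closed. Then $U_k$ and $U_{k+1}$ differ by a parallelogram of area $\eps_{k+1}$. The boundary of $U_k$ consists of two saddle connections with holonomy $\hol(v_k)$. By Lemma \ref{l:angle} their components transverse to $\theta$ are at most $6\eps_k/|v_k|$. Since $\eps_k\le\area(U_k)$, the flow $\psi_s$ in direction $\theta$ satisfies
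\begin{equation}\label{eq:almost}
\frac{\area(U_k\,\triangle\,\psi_sU_k)}{\area(U_k)}\le\frac{24|s|}{|v_k|}\longrightarrow0 .
\end{equation}
By Proposition \ref{p:tree}, the sets $U_k$ converge in measure to a set of area close to $\frac13$. By \eqref{eq:almost} this set is invariant. So $\theta\in\NE(X)$, apart from the countably many discarded directions. With Step 2 this gives $\Hd(\NE(X)\cap I)\ge\frac12$.

\vspace{2mm}

\emph{Step 4: shrinking the smaller piece.} To obtain directions of Keane's type we divide each branch into phases $r=2,3,\dots$. Phase $r$ starts at a root with $R(S)\le2^{-r}c_0\kappa$, and phase 2 starts at $S_0$. Put $K=\lceil12C_12^r/(c_0\eta)\rceil$. Follow the rule until a successor satisfies
\[
\exp(-t^{1/3})\le\eps<\frac{\kappa^2}{400K^3}\qquad\text{and}\qquad\sum_{2^j\ge t/8}\frac1{Q(2^j)}\le\frac\kappa K .
\]
By Proposition \ref{p:tree} this happens on every branch. Replace that successor by the frame obtained from it as follows. Make the move $(1,1)$ if the torus is not the smaller piece. Then make the two moves of Lemma \ref{l:shrink}, and finally apply Lemma \ref{l:test}.

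The new frame is tested. Its smaller area lies in $[\kappa/3,\,0.8\kappa]$, and its cost lies in $[\eps^2,\kappa/K]$. By the choice of $K$ it is a root that can start phase $r+1$.

There are at most five added moves. Each has $n\le1/\eps$ and starts from a cost of at least $\eps^2$. So by \eqref{eq:length} the estimate \eqref{eq:succ} still holds. Step 2 and \eqref{eq:almost} therefore apply to the new tree. Now, however, $\area(U_k)\to0$.

\vspace{2mm}

\emph{Step 5: the singular measure.} Fix a branch of the new tree whose limit $\theta$ contains no saddle connection. Let $\nu_k$ be normalized area on $U_k$. Fix $k_0$ in phase $r_0$. We follow the number $\nu_k(U_{k_0})$ for $k\ge k_0$, starting from the value 1.

A move changes this number by $O(\eps_{k+1}/\area(U_k))$. Summed over the moves of phase $r$ other than the first move of Lemma \ref{l:shrink}, this is $O(2^{-r})$.

For that exceptional move, $U_k$ is the torus and $U_{k+1}$ is a union of its closed geodesics parallel to $v_{k+1}$. Consider the length of the part of such a geodesic that lies in $U_{k_0}$. As the geodesic moves around the torus, the total variation of this length is at most the length of the boundary of $U_{k_0}\cap U_k$ in the torus. This boundary is contained in the slit together with $\partial U_{k_0}$, so its length is at most $3|v_k|$. By \eqref{eq:length},
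\[
|\nu_{k+1}(U_{k_0})-\nu_k(U_{k_0})|\le\frac{3|v_k|}{|v_{k+1}|}\le\frac{6\eps_k}{B_k}=O(2^{-r}).
\]
It follows that $\nu_k(U_{k_0})\ge1-O(2^{-r_0})$ for all $k\ge k_0$.

Let $\mu$ be a weak limit of the $\nu_k$. A small neighborhood of a compact piece of a separatrix has many disjoint forward images under the flow. So by \eqref{eq:almost}, $\mu$ gives no mass to the separatrices or to the zero. The maps $\psi_s$ are continuous elsewhere, so \eqref{eq:almost} also shows that $\mu$ is invariant. Since $U_{k_0}$ is closed, $\mu(U_{k_0})\ge1-O(2^{-r_0})$. As $k_0\to\infty$ this tends to 1, while $\area(U_{k_0})\to0$. Hence $\mu$ is singular.

By Theorem A there are at most two ergodic measures. One of them is singular, so the other is area. Thus $\theta\in\KE(X)$, and Step 2 gives $\Hd(\KE(X)\cap I)\ge\frac12$.
\end{proof}

The corollaries use the following observation. If the ratio of two entries of $\Omega$ is irrational and is not a Liouville number, then $Q(T)$ grows exponentially, and so (P) holds.

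\begin{proof}[Proof of Corollary 1]
(a) As in Step 1, some surface in the $SL_2(\R)$ orbit of $X$ has a frame of arbitrarily small cost. So $\Omega$ is not proportional to an integer vector. Some ratio of its entries is then an irrational algebraic number, and Liouville's inequality applies.

(b) If (P) fails, then $Q(2^j)\le j^2$ for infinitely many $j$. For these $j$ the projective class of $\Omega$ is within $O(\exp(-2^j))$ of one of $O(j^{10})$ rational points. Such classes form a set of dimension 0. In period coordinates, $\Omega$ determines the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. So $X\mapsto\Omega$ is locally a submersion onto a quadric, and its fibers are the 3-dimensional $SL_2(\R)$ orbits. This gives the upper bound. The orbit of a Veech surface gives the lower bound.

(c) In a period chart, each $1/Q(2^j)$ is a lower semicontinuous function of $X$. So the surfaces that fail (P) form a $G_\delta$ set. This set contains the square-tiled surfaces, which are dense. Now apply Theorem 2.
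\end{proof}

\begin{proof}[Proof of Corollary 2]
Up to scale, the unfolding of the table has a splitting in which $v$ and $w$ have holonomies $(1,0)$ and $(0,b-1)$, and $\Lambda$ has periods $(a,0)$ and $(0,1)$. Up to signs and scale, the area vector is $(1,0,0,ab-a,a-b+1)$. Apply Theorem 1 and Remark 1.
\end{proof}

\begin{proof}[Proof of Corollary 3]
The upper bound is in [AC]. For the lower bound fix a suspension vector $\tau\in\R^4$ for the permutation [M1]. For $l\in\R^4_+$ it defines a surface $X(l)$ of genus 2 with one zero and periods $l_k+i\tau_k$. The IET with lengths $l$ is a first return map of the vertical flow on $X(l)$. Shearing $X(l)$ gives $X(l+s\tau)$. So the directions near the vertical on $X(l)$ correspond smoothly to the lengths $l+s\tau$ with $s$ small.

Before the area is normalized, the area vector of $X(l)$ is a linear function of $l$ of rank 3. Hence $X(l)$ satisfies (P) for almost every $l$. By Theorem 1, the lengths of Keane's type meet almost every line through $\R^4_+$ parallel to $\tau$ in a set of dimension $\frac12$. By the slicing inequality [Ma, Theorem 7.7] they have dimension at least $\frac72$. They form a cone, so their intersection with the simplex has dimension at least $\frac52$.
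\end{proof}

\section{References}

\noindent [AC] Athreya, J., Chaika, J.: The Hausdorff dimension of non-uniquely ergodic directions in $\HH(2)$ is almost everywhere $1/2$. Geom. Topol. 19 (2015) 3537--3563.

\noindent [C] Chaika, J.: Hausdorff dimension for ergodic measures of interval exchange transformations. arXiv:0807.2231.

\noindent [CM] Chaika, J., Masur, H.: The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$. Invent. Math. 222 (2020) 749--832.

\noindent [CT] Chaika, J., Trevi\~no, R.: Logarithmic laws and unique ergodicity. J. Mod. Dyn. 11 (2017) 563--588.

\noindent [Ch] Cheung, Y.: Hausdorff dimension of the set of nonergodic directions. With an appendix by M. Boshernitzan. Ann. of Math. (2) 158 (2003) 661--678.

\noindent [CHM] Cheung, Y., Hubert, P., Masur, H.: Dichotomy for the Hausdorff dimension of the set of nonergodic directions. Invent. Math. 183 (2011) 337--383.

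\noindent [ChM] Cheung, Y., Masur, H.: Minimal non-ergodic directions on genus-2 translation surfaces. Ergodic Theory Dynam. Systems 26 (2006) 341--351.

\noindent [EMM] Eskin, A., Mirzakhani, M., Mohammadi, A.: Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space. Ann. of Math. (2) 182 (2015) 673--721.

\noindent [F] Falconer, K.: Fractal Geometry. Wiley, Chichester, 1990.

\noindent [Ka] Katok, A.: Invariant measures of flows on oriented surfaces. Sov. Math. Dokl. 14 (1973) 1104--1108.

\noindent [K] Keane, M.: Non-ergodic interval exchange transformations. Israel J. Math. 26 (1977) 188--196.

\noindent [M1] Masur, H.: Interval exchange transformations and measured foliations. Ann. of Math. (2) 115 (1982) 169--200.

\noindent [M2] Masur, H.: Hausdorff dimension of the set of nonergodic foliations of a quadratic differential. Duke Math. J. 66 (1992) 387--442.

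\noindent [MS] Masur, H., Smillie, J.: Hausdorff dimension of sets of nonergodic measured foliations. Ann. of Math. (2) 134 (1991) 455--543.

\noindent [Ma] Mattila, P.: Geometry of Sets and Measures in Euclidean Spaces. Cambridge University Press, 1995.

\noindent [Mc1] McMullen, C.: Billiards and Teichm\"uller curves on Hilbert modular surfaces. J. Amer. Math. Soc. 16 (2003) 857--885.

\noindent [Mc2] McMullen, C.: Dynamics of $SL_2(\R)$ over moduli space in genus two. Ann. of Math. (2) 165 (2007) 397--456.

\noindent [T] Trevi\~no, R.: On the ergodicity of flat surfaces of finite area. Geom. Funct. Anal. 24 (2014) 360--386.

\noindent [V1] Veech, W.: Interval exchange transformations. J. Analyse Math. 33 (1978) 222--272.

\noindent [V2] Veech, W.: Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards. Invent. Math. 97 (1989) 553--583.

\noindent [W1] Wei, Y.: Dichotomy for the Hausdorff dimension of nonergodic directions on translation surfaces. Ergodic Theory Dynam. Systems 46 (2026) 1323--1364.

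\noindent [W2] Wei, Y.: Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution. arXiv:2611.07833.

\noindent [WY] Wei, Y., Yang, P.: Hausdorff dimension of non-uniquely ergodic directions in eigenform loci. arXiv:2607.24181.

\end{document}
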